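\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dist}{\operatorname{dist}}

\title{\bf Faster Minimum Cuts and Maximum Flows\\ in Directed Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give faster algorithms for minimum $s$-$t$ cuts and maximum $s$-$t$ flows in planar graphs. First, we solve both problems deterministically in $O(n\log\log n)$ time in \emph{directed} planar graphs with arbitrary nonnegative real capacities. This bound was known only for undirected graphs; for directed graphs the best bound was the $O(n\log n)$ of Borradaile and Klein. Second, we obtain the optimal $O(n)$ time on a word RAM when the capacities are integers of at most $\log^{1-\varepsilon}n$ bits, for any fixed $\varepsilon>0$. This is new for undirected graphs as well. Both results use an algorithm that detects negative cycles in a union of Monge matrices, up to a small additive error, in time nearly linear in the number of rows and columns.
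\end{abstract}

\section{Introduction}

Planar networks have been a test case for flow algorithms since the work of Ford and Fulkerson~\cite{FF}. When the source $s$ and the sink $t$ share a face, Hassin~\cite{Has} showed that one shortest path tree in the dual graph gives a maximum flow, and Henzinger {\it et al.}~\cite{HKRS} compute such a tree in linear time. For arbitrary terminals in an undirected planar graph, the algorithms of Reif~\cite{Reif} and of Hassin and Johnson~\cite{HJ} can be made to run in $O(n\log n)$ time~\cite{Fre}. Italiano and Sankowski~\cite{IS} lowered this to $O(n\log\log n)$ for both cuts and flows, and Wulff-Nilsen~\cite{WN} obtained the same bound for cuts; see also the joint paper~\cite{INSW}.

These algorithms need a curve from $s$ to $t$ that interacts with a minimum cut in a controlled way, and they obtain it from the symmetry of the capacities. In a directed graph a minimum cut may cross a shortest dual path many times. Indeed, the directed version of Reif's algorithm proposed in~\cite{JK} turned out to be flawed (see~\cite{LL,MNNW}). The best bound known for directed planar graphs is $O(n\log n)$. It is due to Borradaile and Klein~\cite{BK}, and Erickson~\cite{Eri} gave a simpler analysis. Eisenstat and Klein~\cite{EK} achieve linear time when the capacities are integers with sum $O(n)$. The bound $O(n\log\log n)$ has been reached for two related directed problems: global minimum cuts, by Mozes {\it et al.}~\cite{MNNW}, and non-crossing shortest paths, by Liang and Lu~\cite{LL}.

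Our first contribution removes the assumption that the graph is undirected from the theorems of~\cite{IS}. We compute a minimum $s$-$t$ cut and a maximum $s$-$t$ flow in any directed planar graph in deterministic $O(n\log\log n)$ time (Theorem~\ref{thm:main}). To the best of our knowledge, no $o(n\log n)$ bound was known for either problem, even for polynomially bounded integer capacities. We obtain the missing curve from an almost maximum flow. Such a flow contains a path so heavily loaded that the capacities of its reverse arcs can be ignored, and the remaining problem then reduces to non-crossing shortest paths.

To find the almost maximum flow, we follow~\cite{IS,WN} in dividing the dual graph into clusters of polylogarithmic size, each represented by the distances between its border vertices~\cite{FR}. We must then detect negative cycles in this representation. Karczmarz~\cite{Kar} did so in time sublinear in the number of arcs, and used this to build flow oracles. We need time nearly linear in the number of \emph{vertices}. We achieve it by replacing the distance matrices, in each scaling step, with a sparse graph to which the recent negative-weight shortest path algorithms~\cite{BNW,HJS,Li} apply.

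Our second contribution is a linear time algorithm for integer capacities up to $2^{\log^{1-\varepsilon}n}$ (Theorem~\ref{thm:linear}). In this range it improves the $O(n\log\log n)$ bound for undirected graphs too. We do not obtain linear time for unrestricted capacities. That problem remains open, also in the undirected case.

\section{Flows and Cuts in Directed Planar Graphs}
\label{sec:prelim}

Let $G$ be a connected plane graph with $n$ vertices and $O(n)$ edges. Each edge consists of two opposite \emph{darts} $d$ and $\bar d$, and each dart has a capacity $c(d)\ge0$. A missing arc has capacity zero. A \emph{flow} is a function $f$ on darts with $f(\bar d)=-f(d)$ that is conserved at every vertex other than $s$ and $t$. Its value is denoted by $|f|$. It is \emph{feasible} if $f\le c$, and \emph{acyclic} if the darts with $f>0$ contain no directed cycle. We identify a simple $s$-$t$ path with the unit flow along it.

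Let $\lambda^*$ be the maximum flow value. A graph search tests whether $\lambda^*=0$, so we assume $\lambda^*>0$. A search in the residual graph turns a maximum flow into a minimum cut, so we only discuss flows. Our algorithm adds, subtracts and compares real numbers, and multiplies them by rationals of $O(\log n)$ bits.

The dual graph $G_D$ has the same darts as $G$. In $G_D$, a dart leads from the face on its left to the face on its right. For a function $\phi$ on the vertices of $G_D$ and a dart $d$ from $u$ to $v$ in $G_D$, put $\nabla\phi(d)=\phi(v)-\phi(u)$. For a function $g$ on darts and a walk $W$, let $g(W)$ be the sum of $g$ along $W$.

We may assume that $G_D$ is a simple triangulation. First subdivide its edges, which adds parallel edges of capacity zero to $G$. Then triangulate it with \emph{auxiliary} edges. These get capacity $\Lambda$ in both directions, where $\Lambda$ is at least the total original capacity. This replaces vertices of $G$ by trees of auxiliary edges, and we choose $s$ and $t$ in their trees. Feasible flows extend over the trees, and restrict back, without changing value. Let $m=O(n)$ be the resulting number of darts, and fix a simple $s$-$t$ path $\pi$ in $G$. The following facts are standard~\cite{MN,Eri}.

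\begin{lemma}\label{lem:dual}
The flows of value $\lambda$ are exactly the functions $\lambda\pi+\nabla\phi$. Hence $f(W)=|f|\,\pi(W)$ for every flow $f$ and closed walk $W$ of $G_D$, and for $0\le\lambda\le\lambda^*$ the lengths $c-\lambda\pi$ give no negative cycle in $G_D$. There is a minimum cut $S\ni s$ whose outgoing darts form a simple cycle $C^*$ of $G_D$, with $c(C^*)=\lambda^*$ and $\pi(C^*)=1$.
\end{lemma}

A matrix $M$ is \emph{Monge} if $M(a,b)+M(a',b')\le M(a,b')+M(a',b)$ whenever $a<a'$ and $b<b'$. Adding a constant to a row or a column preserves this property. If $u_1,\dots,u_k,v_l,\dots,v_1$ appear in this order around a face, then the matrix $\dist(u_i,v_j)$ is Monge, because paths with interleaved ends must meet.

We use the following deterministic algorithms. Here $k$ is the size of the input graph.
\begin{itemize}
\item[(A1)] Single-source distances in a planar digraph with nonnegative lengths can be computed in $O(k)$ time~\cite{HKRS}.
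\item[(A2)] In a plane digraph with nonnegative lengths, any $q$ distances whose sources lie on one face can be computed in $O((k+q)\log k)$ time~\cite{Kle}.
\item[(A3)] A maximum flow in a planar digraph can be computed in $O(k\log k)$ time~\cite{BK}.
\item[(A4)] Let $u_1,\dots,u_l,v_l,\dots,v_1$ appear in this order around a face of a simple connected plane graph with nonnegative dart lengths. All the values $\dist(u_i,v_i)$ can be computed in $O(k\log\log k)$ total time~\cite[Lemma~4.1]{LL}.
\item[(A5)] A flow $f$ in a planar graph can be turned in $O(k)$ time into an acyclic flow $f'\le\max(f,0)$ of the same value~\cite{KN}.
\item[(A6)] In any digraph with integer lengths of absolute value $k^{O(1)}$, one can find either a negative cycle or all distances from a given source in $k\log^{O(1)}k$ time~\cite{HJS,Li}.
\end{itemize}

\subsection{Using an Almost Maximum Flow}

The next lemma uses the idea of abundant arcs from strongly polynomial flow algorithms~\cite{Tar,Orl}. The offsets $x_i$ in its proof are dual variables of a Monge assignment problem~\cite{Hof}.

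\begin{lemma}\label{lem:exact}
Given a feasible flow $f$ with $\lambda^*-|f|\le |f|/m^2$, a maximum flow can be computed with two calls to {\rm(A4)} and $O(n)$ further time.
\end{lemma}
\begin{proof}
Let $\Delta=|f|/m^2$. The darts with $f\ge m\Delta$ contain a simple $s$-$t$ path $\Gamma=d_1,\dots,d_k$, since otherwise less than $|f|$ would leave the set reachable from $s$ along them. Let $c'=\min(c-f,\Delta)$.

Suppose that $d_i$ leads from $p_i$ to $q_i$ in $G_D$. Let $D$ be $G_D$ without the edges of $\Gamma$, with lengths $c'$. Since $\Gamma$ is a simple path, $D$ is connected, and $q_1,\dots,q_k,p_k,\dots,p_1$ appear in this order around one of its faces. (Pendant edges of length zero make these vertices distinct.) So $A(i,j)=\dist_D(q_i,p_j)$ is Monge. Compute all $A(i,i)$ and all $A(i,i+1)$ by (A4), and set
\[
x_1=0,\qquad x_{i+1}=x_i+A(i,i+1)-A(i+1,i+1),\qquad \phi(v)=\min_i\,\bigl(x_i+\dist_D(q_i,v)\bigr).
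\]
We obtain $\phi$ from (A1), after placing a new source in that face and shifting the $x_i$ to be nonnegative. When $i$ increases by one, $x_i+A(i,j)$ changes by
\[
A(i,i+1)+A(i+1,j)-A(i+1,i+1)-A(i,j).
\]
By the Monge property this is at most zero for $i<j$ and at least zero for $i\ge j$. Hence $\phi(p_j)=x_j+A(j,j)$. Clearly $\phi(q_j)\le x_j$.

Let $\rho=\min_i\,(A(i,i)+c'(d_i))\ge0$ and let $g=\rho\Gamma+\nabla\phi$, a flow of value $\rho$. We claim that $f+g$ is feasible. On the darts of $D$ we have $g=\nabla\phi\le c'$. Also $g(d_i)\le\rho-A(i,i)\le c'(d_i)$. Finally, consider the set of the first $i$ vertices of $\Gamma$. Its net outflow under $g$ is $\rho\ge0$, and every dart leaving it other than $d_i$ belongs to $D$ and carries at most $\Delta$. Thus $g(\bar d_i)\le m\Delta\le f(d_i)\le c(\bar d_i)-f(\bar d_i)$, which proves the claim.

The residual network of $f$ has an acyclic feasible flow $g^*$ of value $\lambda^*-|f|\le\Delta$, and so $g^*\le c'$. Take $i$ attaining $\rho$, and let $W$ be the closed walk formed by $d_i$ and a shortest path from $q_i$ to $p_i$ in $D$. Then $\Gamma(W)=1$. Lemma~\ref{lem:dual}, with $\Gamma$ in place of $\pi$, gives $|g^*|=g^*(W)\le c'(W)=\rho$. So $f+g$ is maximum.
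\end{proof}

\section{Cluster Partitions}

An \emph{$r$-partition} of $G_D$ is a family of $O(n/r)$ connected subgraphs, called \emph{clusters}, that cover all edges and have $O(r)$ edges each. A vertex in more than one cluster is a \emph{border} vertex, and each cluster has $O(\sqrt r)$ of them. Each cluster has at most $\kappa=O(1)$ distinguished faces, called \emph{holes}. Its border vertices lie on its holes, and its other faces are faces of $G_D$. Klein, Mozes and Sommer~\cite{KMS} compute an $r$-partition of a triangulation in $O(n)$ time. We will take $r$ polylogarithmic in $n$, and we assume that $n$ is large enough for every cluster to have a border vertex.

A \emph{Monge graph} consists of a vertex set and a list of Monge matrices whose rows and columns are labelled by vertices, possibly with repetitions. Each entry is an arc, of that length, from the label of its row to the label of its column. Entries must be accessible in constant time. The \emph{size} of the graph is the total number of vertices, rows and columns. The next lemma is a form of the dense distance graphs of~\cite{FR,MW}. We include a proof in Appendix~\ref{app:monge}.

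\begin{lemma}\label{lem:ddg}
Let $Q$ be a connected plane graph with $O(r)$ edges, nonnegative dart lengths, and $O(\sqrt r)$ terminals lying on $O(1)$ given faces. There is a Monge graph of size $O(\sqrt r\log r)$ on the terminals such that every arc $ab$ has the length of some walk from $a$ to $b$ in $Q$, and for all $a\ne b$ some arc $ab$ has length $\dist_Q(a,b)$. It can be built in $O(r)$ time plus $O(1)$ calls to {\rm(A2)} with $k,q=O(r)$.
\end{lemma}

\subsection{Negative Cycles in Monge Graphs}

We first show that the small entries of a nonnegative Monge matrix have a short approximate description. This is in the spirit of the sparse reachability substitutes of Subramanian~\cite{Sub}.

\begin{lemma}\label{lem:intervals}
Let $M\ge0$ be a Monge matrix with $k$ rows and columns in total, and let $\theta>0$. Call a row or column \emph{active} if it has an entry at most $\theta$. In $O(k\log k)$ time we can find, for every active row $a$, an interval $I_a$ in the list of active columns such that
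\[
M(a,b)\le\theta\ \Longrightarrow\ b\in I_a\ \Longrightarrow\ M(a,b)\le3\theta .
\]
\end{lemma}
\begin{proof}
If $b<b'<b''$ and $b'$ is active, then for every row $a$,
\begin{equation}\label{eq:convex}
M(a,b')\le\theta+\max\{M(a,b),M(a,b'')\}.
\end{equation}
To see this, take $a'$ with $M(a',b')\le\theta$. The case $a'=a$ is trivial. If $a'>a$ then $M(a,b')+M(a',b'')\le M(a,b'')+\theta$. If $a'<a$ then $M(a,b')+M(a',b)\le M(a,b)+\theta$. Since $M\ge0$, (\ref{eq:convex}) follows.

Compute all row and column minima~\cite{SMAWK}. Let $a$ be an active row with its minimum in column $b_0$. By bisection among the active columns, find $b^+\ge b_0$ such that $M(a,b^+)\le2\theta$ and the next active column $b'$, if there is one, has $M(a,b')>2\theta$. This needs no monotonicity. Find $b^-\le b_0$ symmetrically, and let $I_a$ run from $b^-$ to $b^+$. By~(\ref{eq:convex}), the entries of row $a$ in $I_a$ are at most $3\theta$. An entry at most $\theta$ to the right of $b'$ would give $M(a,b')\le2\theta$ by~(\ref{eq:convex}), which is false. The left side is symmetric.
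\end{proof}

A constant factor approximation is enough for one step of a scaling algorithm like Goldberg's~\cite{Gol}. Given $\phi$, the \emph{reduced length} of an arc $ab$ is its length plus $\phi(a)-\phi(b)$.

\begin{lemma}\label{lem:negative}
Let $X$ be a Monge graph of size $N$ with all lengths at least $-U$, and let $0<\eta\le U/2$. In $N\log^{O(1)}N\cdot\log(U/\eta)$ time we can either correctly report that $X$ has a negative cycle, or find $\phi$ under which all reduced lengths are at least $-\eta$.
\end{lemma}
\begin{proof}
Start with $\phi=0$. It suffices to describe a step that improves a lower bound of $-12u$ on the reduced lengths to $-11u$. For each matrix of $X$, let $M$ be the matrix of reduced lengths plus $12u$. It is nonnegative and Monge.

We build an ordinary digraph $Y$ that contains the vertices of $X$. For each $M$ and each $j=0,\dots,\lceil\log_2N\rceil$, apply Lemma~\ref{lem:intervals} with $\theta=2^{j+1}u$. Add a balanced binary tree whose leaves are the active columns. Direct its arcs towards the leaves, and add an arc from each leaf to the label of its column. All these arcs have length zero. For each active row $a$, add arcs of length $2^j-2$ from the label of $a$ to $O(\log N)$ tree nodes whose leaf sets partition $I_a$. The graph $Y$ has $O(N\log^2N)$ arcs, with integer lengths in $[-1,2N]$. Run (A6) on $Y$ from a new source joined to the vertices of $X$ by arcs of length zero.

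A passage through a tree of $Y$ corresponds to an entry $M(a,b)\le6\cdot2^ju$. The reduced length of this entry is at most $6u(2^j-2)$, which is $6u$ times the length of the passage. So a negative cycle in $Y$ implies one in $X$, and we report it.

Otherwise we obtain distances $y$, with $-N\le y\le0$ on the vertices of $X$. Replace $\phi$ by $\phi+uy$. Identifying rows and columns with their labels, we must show that
\[
M(a,b)+u\,(y(a)-y(b))\ge u .
\]
This is clear if $M(a,b)>2Nu$. If not, let $j\ge0$ be least with $M(a,b)\le2^{j+1}u$. Then $M(a,b)\ge(2^j-1)u$. Also $b\in I_a$ for this $j$, so $y(b)-y(a)\le2^j-2$. The inequality follows.
\end{proof}

\subsection{Separating Clusters}

We will search for $\lambda^*$ by applying Lemma~\ref{lem:negative} to the lengths $c-\lambda\pi$, but we cannot afford to recompute the matrices for each $\lambda$. For a cluster $P$, let $G_P$ be its planar dual. It arises from $G$ by identifying the vertices that lie in each face of $P$ and keeping the edges of $P$.

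Call $P$ \emph{separating} if $s$ and $t$ lie in different faces of $P$. In this case flows of $G$ restrict to flows of $G_P$, so the maximum flow value $\lambda_P$ of $G_P$ is at least $\lambda^*$. If $P$ is not separating, then $\pi$ restricts to a circulation of $G_P$. Then $\pi=\nabla h_P$ on $P$ for an integer function $h_P$, and changing $\lambda$ only shifts rows and columns. We put $\gamma_P=0$ and $\lambda_P=\infty$ for such a cluster.

In a separating cluster, shortest paths wind more and more around $s$ as $\lambda$ grows. The next lemma shows that a bounded amount of winding suffices to capture $C^*$.

\begin{lemma}\label{lem:winding}
Let $P$ be separating and let $L=\kappa+3$. From a maximum flow of $G_P$ we can compute in $O(r)$ time a simple $s$-$t$ path $\gamma_P$ in $G_P$ and an integer function $h_P$, with $\pi=\gamma_P+\nabla h_P$ on $P$, such that $|\gamma_P(R)|\le L$ for every subpath $R$ of $C^*$ contained in $P$.
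\end{lemma}
\begin{proof}
Make the flow acyclic by (A5), and write it as $f_P=\lambda_P(\pi+\nabla z)$, with $z=0$ at some vertex. For $\theta\in[0,1)$ let
\[
g_\theta=\pi+\nabla\lfloor z+\theta\rfloor .
\]
The value $g_\theta(d)$ is $f_P(d)/\lambda_P$ rounded up or down, and its mean over $\theta$ is $f_P(d)/\lambda_P$. In particular $g_\theta$ is positive only where $f_P$ is. So $g_\theta$ is an acyclic integer flow of value one, that is, a simple $s$-$t$ path in $G_P$. We take $\gamma_P=g_0$ and $h_P=-\lfloor z\rfloor$. Since $|\nabla z|\le2$, the floors can be found along a spanning tree with $O(1)$ additions and comparisons per vertex.

A dart $d$ lies on $g_\theta$ for at most a fraction $c(d)/\lambda_P$ of all $\theta$. Since $c(C^*)\le\lambda_P$, some $g_\theta$ contains at most one dart of $C^*$. Split this path at the holes it visits. This gives at most $\kappa+1$ parts, each of which is a path in $G$. Along each part, darts leaving the minimum cut $S$ alternate with darts entering it. At most one dart leaves $S$ in total, so at most $\kappa+2$ enter it. Hence $|g_\theta(R)|\le\kappa+2$. Finally, $g_\theta-g_0$ is the gradient of a function with values in $\{0,1\}$, so $|g_\theta(R)-g_0(R)|\le1$.
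\end{proof}

\section{Computing Maximum Flows}

Let $\delta=m^{-4}$. We first approximate the value $\lambda^*$, and then find a flow of nearly this value.

For a separating cluster $P$, let $\widehat P$ have the vertices $(v,i)$ with $v\in P$ and $|i|\le L$. Each dart $d=uv$ of $P$ gives darts of length $c(d)$ from $(u,i)$ to $(v,i+\gamma_P(d))$, whenever both ends exist. In other words, we cut $P$ open along $\gamma_P$ and join $2L+1$ copies side by side; this is a finite part of the universal cover used in~\cite{Eri}. Since $\gamma_P$ is a simple path of $G_P$, the graph $\widehat P$ is connected and plane. The copies of border vertices lie on $O(1)$ faces, namely the outer face and the copies of holes. If $P$ is not separating, let $\widehat P$ be the single copy $i=0$.

Apply Lemma~\ref{lem:ddg} once to each $\widehat P$, with the copies of border vertices as terminals. An arc from $(u,i)$ to $(v,j)$ has length $c(W)$ for a walk $W$ in $P$ with
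\[
\pi(W)=(j+h_P(v))-(i+h_P(u)).
\]
Regard it as an arc from $u$ to $v$ of length $c(W)-\lambda\pi(W)$. This only relabels and shifts rows and columns. Over all clusters we obtain, for every $\lambda$, a Monge graph $X(\lambda)$ on the border vertices. Its size is $N=O(n\log r/\sqrt r)$, and its lengths are at least $-O(r)\lambda$.

We \emph{test} a value $\lambda>0$ as follows. If $\lambda>\min_P\lambda_P$, reject. Otherwise apply Lemma~\ref{lem:negative} to $X(\lambda)$ with $\eta=\delta\lambda/m$. Reject if it reports a negative cycle, and accept if it does not.

\begin{lemma}\label{lem:test}
If $\lambda$ is rejected then $\lambda>\lambda^*$. If $\lambda$ is accepted then $(1-\delta)\lambda\le\lambda^*$.
\end{lemma}
\begin{proof}
A negative cycle of $X(\lambda)$ gives a negative closed walk of $G_D$ under $c-\lambda\pi$. The first claim thus follows from Lemma~\ref{lem:dual} and $\lambda_P\ge\lambda^*$.

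Suppose that $\lambda$ is accepted. If $C^*$ has at most one border vertex, it lies in a single cluster $P$. As $\pi(C^*)=1$, this cluster is separating, and $\lambda\le\lambda_P\le c(C^*)=\lambda^*$. Otherwise the border vertices divide $C^*$ into at most $m$ subpaths, each with distinct ends and contained in one cluster $P$. By Lemma~\ref{lem:winding}, applied to its prefixes, each subpath lifts to a path of $\widehat P$ starting in copy $0$. So $X(\lambda)$ has a cycle with at most $m$ arcs and length at most $c(C^*)-\lambda\pi(C^*)=\lambda^*-\lambda$. Summing reduced lengths around it gives $\lambda^*-\lambda\ge-m\eta=-\delta\lambda$.
\end{proof}

\begin{lemma}\label{lem:value}
With $O(\log n)$ tests and $O(n)$ further time we can find $\lambda$ with $(1-2\delta)\lambda^*\le\lambda\le\lambda^*$.
\end{lemma}
\begin{proof}
Let $c_1$ be the least positive capacity, so that $c_1\le\lambda^*$, and let $c_2=\infty$. While some capacities lie strictly between $c_1$ and $c_2$, test their median. It replaces $c_1$ if accepted and $c_2$ if rejected. The median computations take $O(n)$ time in total. At the end $\lambda^*<c_2$, so the darts of capacity greater than $c_1$ contain no $s$-$t$ path. Hence $\lambda^*\le mc_1$.

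Now bisect $[c_1,mc_1]$ in the same way until its length is at most $\delta c_1$. Its lower end $x$ then satisfies $(1-\delta)x\le\lambda^*\le(1+\delta)x$. Return $\lambda=(1-\delta)x$.
\end{proof}

The graph $X(\lambda)$ omits paths that wind many times, so it does not give a flow directly. Now that $\lambda$ is fixed, however, we can afford to compute the matrices once more.

\begin{lemma}\label{lem:flow}
Given $0<\lambda\le\lambda^*$, we can compute a feasible flow of value at least $(1-m\delta)\lambda$. This takes $O(n)$ time, one application of Lemma~\ref{lem:negative}, and for each cluster at most one application of {\rm(A3)} and of Lemma~\ref{lem:ddg}.
\end{lemma}
\begin{proof}
For each separating cluster $P$, find a feasible flow of value $\lambda$ in $G_P$. To do so, attach a new source to $s$ by an arc of capacity $\lambda$ and use (A3). For the other clusters take the zero flow. In both cases this \emph{local flow} has the form $\lambda\pi+\nabla\phi_P$ on $P$.

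Apply Lemma~\ref{lem:ddg} to $P$ with the nonnegative lengths $c-\lambda\pi-\nabla\phi_P$, and then cancel $\phi_P$ by shifting rows and columns. Over all clusters we get a Monge graph that represents the distances $\dist_P$ under $c-\lambda\pi$. It has no negative cycle, and its lengths are at least $-m\lambda$. Lemma~\ref{lem:negative} with $\eta=\delta\lambda$ gives $\phi$ such that $\phi(b)\le\phi(a)+\dist_P(a,b)+\eta$ for all border vertices $a,b$ of each cluster $P$.

For $v\in P$ let $\psi_P(v)=\min_a(\phi(a)+\dist_P(a,v))$, where $a$ ranges over the border vertices of $P$. This takes one run of (A1) per hole, using the nonnegative lengths above. For a border vertex $v$ we have $\psi_P(v)\le\phi(v)\le\psi_P(v)+\eta$. For every other vertex put $\phi(v)=\psi_P(v)$. Then $f=\lambda\pi+\nabla\phi$ is a flow of value $\lambda$ with $f\le c+\eta$.

To remove the violations, make $f$ acyclic by (A5) and lower it to $c$ on each dart where it exceeds $c$. The total decrease is at most $m\eta$. Visit the vertices other than $s$ and $t$ in topological order, and reduce the outflow wherever it exceeds the inflow. This only moves deficits forward, so $t$ loses at most $m\eta$ altogether. Then visit them in reverse order, and reduce the inflow wherever it exceeds the outflow. This restores conservation and does not affect $t$.
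\end{proof}

\begin{theorem}\label{thm:main}
A maximum $s$-$t$ flow and a minimum $s$-$t$ cut in a directed planar graph with nonnegative real capacities can be computed deterministically in $O(n\log\log n)$ time.
\end{theorem}
\begin{proof}
Lemmas~\ref{lem:value} and~\ref{lem:flow} give a feasible flow $f$ with
\[
|f|\ge(1-(m+2)\delta)\,\lambda^*\ge\Bigl(1-\frac1{2m^2}\Bigr)\lambda^* .
\]
So $\lambda^*-|f|\le|f|/m^2$, and Lemma~\ref{lem:exact} gives a maximum flow.

Lemma~\ref{lem:negative} is used $O(\log n)$ times, always with $U/\eta=n^{O(1)}$. This costs $O((n/\sqrt r)\log^\beta n)$ in total, for an absolute constant $\beta$. Set $r=\log^{2\beta}n$. The algorithm then takes $O(n)$ time apart from the following calls:
\begin{itemize}
\item[(i)] at most two calls to (A3) per cluster, of size $O(r)$;
\item[(ii)] $O(1)$ calls to (A2) per cluster, with $k,q=O(r)$;
\item[(iii)] two calls to (A4).
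\end{itemize}
The first two kinds cost $O(n\log r)=O(n\log\log n)$ in total, and so does the third.
\end{proof}

By the linear time reduction of Kaplan and Nussbaum~\cite{KN}, the same bound holds for maximum flows when the vertices have capacities too.

\section{Linear Time for Short Integer Capacities}

In this section we work on a word RAM with $\Omega(\log n)$-bit words. Fix $0<\varepsilon<1$, let $w=\log^{1-\varepsilon}n$, and call an integer \emph{short} if it has $O(w)$ bits. Any polynomial time function on strings of $o(\log n)$ bits can be tabulated in $o(n)$ time, and we build the tables we need at the start. The next lemma is proved in Appendix~\ref{app:short}.

\begin{lemma}\label{lem:shortmssp}
If $k\le\log^{O(1)}n$ and all lengths are short, then {\rm(A2)} can be carried out in $O(k+q)$ time.
\end{lemma}

\begin{lemma}\label{lem:shortflow}
An integral maximum flow in a planar digraph of size $k\le\log^{O(1)}n$ with short capacities can be computed in $O(k)$ time.
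\end{lemma}
\begin{proof}
Run the algorithm of Theorem~\ref{thm:main} on this graph. Fractions arise only from $\delta$ and $\eta$, from $O(\log k)$ bisections, and from the $O(\log k)$ powers of $11/12$ in Lemma~\ref{lem:negative}. So all numbers have a common denominator $k^{O(1)}$. They are at most $k^{O(1)}$ times the largest capacity, so they are short after scaling.

The clusters have size $\log^{O(1)}k=(\log\log n)^{O(1)}$. A call of kind (i) therefore has an input of $o(\log n)$ bits, and we answer it from a table. Calls of kinds (ii) and (iii) take linear time by Lemma~\ref{lem:shortmssp}.

Let $f$ be the resulting flow. Its value is an integer. Running (A1) on the lengths $c-f$ yields the distances $\phi$ from one dual vertex under the integer lengths $c-|f|\pi$. Then $|f|\pi+\nabla\phi$ is an integral maximum flow.
\end{proof}

\begin{theorem}\label{thm:linear}
For every fixed $\varepsilon>0$, a maximum $s$-$t$ flow and a minimum $s$-$t$ cut in a directed planar graph with integer capacities at most $2^{\log^{1-\varepsilon}n}$ can be computed deterministically in $O(n)$ time on a word RAM.
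\end{theorem}
\begin{proof}
Take $\Lambda=n^2$, which for large $n$ exceeds twice the total original capacity. We deal with the three kinds of calls in Theorem~\ref{thm:main}. Some care is needed because $\Lambda$ is not short.

(i) Let $P$ be separating. If $G_P$ has a simple $s$-$t$ path of auxiliary edges, take it as $\gamma_P$. The cycle $C^*$ uses no auxiliary edge, so the conclusion of Lemma~\ref{lem:winding} holds. Also $\lambda_P\ge\Lambda$, and $\lambda\gamma_P$ is a local flow for every $\lambda\le\Lambda$. If there is no such path, then $\lambda_P$ is at most the total original capacity in $P$, which is short. We may then replace $\Lambda$ by this total in $G_P$ and use Lemma~\ref{lem:shortflow}. In all cases we make the local flows acyclic.

(ii) In $\widehat P$, every length is short or equal to $\Lambda$. We will use Lemma~\ref{lem:flow} only with the integer $\lambda=\lambda^*$. There the lengths passed to Lemma~\ref{lem:ddg} are short, except that auxiliary darts have lengths within $\lambda^*$ of $\Lambda$. Reset these to $\Lambda$. This changes the auxiliary capacities but leaves them above the total original capacity, so the flow problem is unaffected.

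Now, in each call to (A2), replace $\Lambda$ by a short integer $\Lambda'$ larger than the sum of all other lengths in that call. Since $\Lambda$ also exceeds this sum, the shortest paths do not change. We apply Lemma~\ref{lem:shortmssp} and recover each true distance from its quotient and remainder modulo $\Lambda'$.

(iii) We avoid these calls altogether. For an integer $\lambda\le\Lambda$ we have $\delta\lambda<1$, so by Lemma~\ref{lem:test} the test accepts exactly when $\lambda\le\lambda^*$. Binary search thus finds $\lambda^*$. Follow the proof of Lemma~\ref{lem:flow} with $\lambda=\lambda^*$, but with $\eta=1/(2N)$, where $N$ is the size of the Monge graph. All its lengths are integers. By sorting the fractional parts of $\phi$, find $\theta$ such that no $\phi(v)+\theta$ has its fractional part in $[0,\eta)$. For an arc $ab$ of length $\ell$,
\[
\lfloor\phi(b)+\theta\rfloor=\lfloor\phi(b)+\theta-\eta\rfloor\le\lfloor\phi(a)+\theta\rfloor+\ell .
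\]
So $\lfloor\phi+\theta\rfloor$ satisfies all constraints with no error. Extending it into the clusters as in Lemma~\ref{lem:flow} gives a feasible flow of value $\lambda^*$.
\end{proof}

\appendix

\section{Computation of Monge Graphs: Proof of Lemma~\ref{lem:ddg}}
\label{app:monge}

Replace each terminal by a pendant vertex in one of the given faces, attached by an edge of length zero.

We break ties as in~\cite{EFL}. Using a dual spanning tree, compute an antisymmetric integer function $\alpha$ on darts that sums to one around each bounded face. Its absolute values are at most the number of faces. Replace each length $\ell(d)$ by the triple $(\ell(d),1,\alpha(d))$, ordered lexicographically. Two distinct shortest paths with the same ends would contain two internally disjoint subpaths with the same ends and equal $\alpha$. But the difference of their $\alpha$ values is, up to sign, the number of faces they enclose, which is not zero. So shortest paths are unique.

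For the terminals on one face, split their cyclic order into two halves. Take the two Monge matrices of distances from each half to the other, and recurse on both halves. This gives $O(\sqrt r\log r)$ rows and columns, and one call to (A2) supplies the $O(r)$ entries.

For an ordered pair of distinct faces $F,F'$, view $Q$ as drawn on an annulus, with the terminals of $F$ and $F'$ on its two boundary circles. Use (A1) to find the shortest path $R$ from some terminal of $F$ to some terminal of $F'$. Cut the annulus along $R$ and join copies $Q_i$, $i\in\mathbb Z$, into a strip. Let $R_i$ be the copy of $R$ between $Q_{i-1}$ and $Q_i$. Take any shortest path from a terminal of $F$ to a terminal of $F'$, and let $Z$ be its lift starting in $Q_0$. Since the path is simple, $Z$ is disjoint from its translates.

Suppose that $Z$ meets $R_2$. Let $x$ and $y$ be its first vertices on $R_1$ and $R_2$, and let $x'\ne y$ be the translate of $x$ on $R_2$. If $x'$ precedes $y$ on $R_2$, then by uniqueness the part of $Z$ from $x$ to $y$ projects to a subpath of $R$. This puts $y$ on $R_1$, which is impossible. If $y$ precedes $x'$, translate the part of $Z$ up to $x$ by one copy. The translate ends at $x'$, and in the half-strip bounded by $R_2$ it separates the start of $Z$ from $y$. So it meets $Z$, which is again impossible. By symmetry $Z$ also avoids $R_{-1}$.

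Thus $Z$ lies in $Q_{-1}\cup Q_0\cup Q_1$. In this graph, take the distances from the terminals of $F$ in $Q_0$ to all copies of the terminals of $F'$. These two sets occupy disjoint arcs of the outer face. So the matrix is Monge, and one call to (A2) computes it. Every entry is the length of a walk in $Q$, and every required distance occurs. \qed

\section{Distances with Short Lengths: Proof of Lemma~\ref{lem:shortmssp}}
\label{app:short}

We use the contraction idea of Das {\it et al.}~\cite{DKPW}. Their recursion halves the set of sources. We use tables to split it into $B=\lceil\log^{\varepsilon/8}n\rceil$ parts in linear time, so that the recursion has constant depth.

Break ties as in Appendix~\ref{app:monge}, encoding the triples as positive short integers. Make the sources pendant vertices $s_1,\dots,s_K$ with no incoming darts, placed in this order on a circle around the graph $Q$. The graphs to which we apply the lemma are connected and have both darts of every edge. So each source has a unique shortest path to each non-source vertex, and the recursion will preserve this. In particular, two shortest paths to the same vertex coincide once they meet. Let $T_i$ be the shortest path tree of $s_i$.

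\paragraph{Contraction.}
Fix $i<j$. A non-source vertex is \emph{split} if its parent darts in $T_i$ and $T_j$ differ. From any other non-source vertex $v$, the common parent darts lead back to a first split vertex $\sigma(v)$. The paths from $s_i$ and $s_j$ to $\sigma(v)$ meet only there. Together with the arc $s_i,\dots,s_j$ of the circle they bound a disc. Call $v$ \emph{safe} if it lies outside this disc. This is decided by the cyclic order at $\sigma(v)$ of the two parent edges and the first edge towards $v$.

If $v$ is safe and $i\le l\le j$, then the shortest path from $s_l$ to $v$ meets one of the two paths bounding the disc. So it ends with the common path from $\sigma(v)$ to $v$. Define $Q[i,j]$ as follows. Delete the sources outside $[i,j]$. Merge each safe vertex $v$ into $\sigma(v)$, deleting the darts that enter $v$ and adding $\dist(\sigma(v),v)$ to those that leave it. Remove loops, and keep only the shortest of parallel darts. The result is a planar minor of $Q$. It preserves the distances, and the uniqueness of shortest paths, from the remaining sources. A query for a safe vertex $v$ becomes a query for $\sigma(v)$ plus a known offset.

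Choose at most $B+1$ evenly spaced \emph{sampled} sources, including $s_1$ and $s_K$. We claim that the graphs $Q[i,j]$ for consecutive sampled $i,j$ have total size $O(k)$. The shortest paths from the sampled sources to a vertex $v$ form a plane tree. The sources that reach $v$ through a given dart are cyclically consecutive, so $v$ is split for at most $\deg(v)$ pairs. The subtree spanned by the sampled sources cuts the inside of the circle into disjoint regions, one for each arc, and the discs above are among these regions. So there is at most one pair for which $v$ is neither split nor safe. Hence the graphs have $O(k)$ vertices in total. They are simple and planar, so the claim follows.

We answer the queries from sampled sources directly and pass the others to the graphs $Q[i,j]$. Since $K\le\log^{O(1)}n$, the depth is $O(1)$. The total size therefore stays $O(k)$ and the lengths stay short. It remains to carry out one step in $O(k+q)$ time.

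\paragraph{Computing the trees.}
If $k\le B^4$, the whole instance has $O(B^4w)=o(\log n)$ bits, and each query is one table lookup. Otherwise take a $B^4$-partition of a triangulation of $Q$, and assign each edge of $Q$ to one cluster containing it. There are $O(k/B^2)$ incidences between clusters and border vertices. Encode each cluster together with its lengths, its border vertices, the indices of its sources, and the position of each edge in the cyclic order at each of its ends. This string has $o(\log n)$ bits, even after we append $O(1)$ short numbers per vertex.

For each sampled source, run Dijkstra's algorithm on the border vertices. Each cluster records the distances of its settled border vertices, and the source if it contains it. One lookup gives the closest unsettled border vertex reached from these within the cluster, and a global heap holds these candidates. Settling a vertex costs $O(\log k)$ for each cluster containing it. Over all sampled sources the time is $O(B\cdot(k/B^2)\log k)=O(k)$.

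The border distances determine all distances inside a cluster. They also determine the tree darts in it, since these are exactly the tight darts.

\paragraph{Computing $Q[i,j]$.}
Append $i$, $j$ and both vectors of border distances to each cluster. One lookup per incidence finds the parent darts of the border vertices, and hence which of them are split. For every other border vertex, one lookup follows the common parent darts back to the nearest split or border vertex and returns the first edge of that path. A traversal of the resulting forest finds $\sigma(v)$ for each such border vertex $v$ and decides whether $v$ is safe.

Append to each cluster the status of its border vertices and the positions of their parent edges. The string now determines the status of every vertex in the cluster. One lookup returns the cluster with the unwanted sources deleted, each safe non-border vertex merged into its nearest split or border ancestor, and loops and parallel darts removed. This is a simple planar graph whose vertices are border vertices or vertices of $Q[i,j]$.

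Take the union of these graphs and merge the safe border vertices. Remove parallel darts by bucket sorting, and use a linear time planarity algorithm to embed the result with its sources in order on the outer face. This yields $Q[i,j]$ in time $O(k/B^2+|Q[i,j]|)$, which sums to $O(k)$ over all pairs. Each query is answered or redirected with $O(1)$ further lookups. \qed

\end{document}
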